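\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Fuk}{Fuk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator*{\colim}{colim}
\def\H{\mathcal{H}}
\def\O{\mathcal{O}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\bL{\mathbf{L}}
\def\bK{\mathbf{K}}

\title{Exponentiated descent for Heegaard Floer theory\\ of Weinstein four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Higher-dimensional Heegaard Floer theory deforms the symmetric powers of a Fukaya category by counting holomorphic curves of every genus. We construct it for four-dimensional Liouville sectors and prove that, for Weinstein sectors and to all orders in the genus parameter, gluing along a hypersurface corresponds to a relative tensor product of categories. This confirms an expectation of Shende and Zhou in dimension four, over $\mathbb{F}_2$. We also obtain restriction functors to Weinstein subdomains, and a presentation of the theory of any Weinstein four-manifold from a Lefschetz fibration.
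\end{abstract}

\section{Introduction}

Heegaard Floer homology counts holomorphic disks in a symmetric power of a surface. Lipshitz \cite{Lip} rewrote these as maps to the surface from branched covers of the disk. In that form the definition makes sense for a target $X$ of any dimension, which is the starting point of Colin, Honda and Tian \cite{CHT}. Their objects are tuples of disjoint Lagrangians, and a cover with $b$ branch points has weight $\hbar^b$. Real dimension four is distinguished, because there $\hbar$ has degree zero. For complex surfaces such counts are counts of disks in the Hilbert scheme \cite{MS}. For cotangent bundles of surfaces they produce surface Hecke algebras, among them the double affine Hecke algebra \cite{HTY}.

Shende and Zhou \cite{SZ} proved that, for a surface, the sum of the Fukaya categories of all symmetric powers turns gluing along strips into relative tensor products. They predicted a similar `exponentiated sectorial descent' for the theory of \cite{CHT}. Their proof covers the symmetric powers by Liouville sectors. It does not apply in higher dimensions, where symmetric powers are singular.

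Here we prove the prediction in dimension four. We use the following language.

\begin{definition}
A \emph{system of blocks} in a Liouville sector $X$ is a countable poset $\B$, with a connected subsector of $X$ assigned to each element. If $B'\le B$, we require that $B'\subset B$, and that each component of $\partial B'$ is either a component of $\partial B$ or disjoint from $\partial B$. A \emph{region} is a finite set of pairwise disjoint blocks, which we identify with its union. We write $V\le U$ if each block of $V$ is $\le$ a block of $U$.

A \emph{factorizable family} assigns a category $\mathcal{F}(U)$ to each region, with coherently associative, symmetric and unital functors
$$\mathcal{F}(U_1)\otimes\cdots\otimes\mathcal{F}(U_r)\to\mathcal{F}(U)\qquad\text{for }U_1\sqcup\cdots\sqcup U_r\le U,$$
which are equivalences when $U=U_1\sqcup\cdots\sqcup U_r$.
\end{definition}

\begin{example}
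Write $\Fuk(U)$ for the wrapped Fukaya category of \cite{GPS1}. It takes disjoint unions to direct sums. Let $\Sym^\kappa\mathcal{C}=(\mathcal{C}^{\otimes\kappa})_{hS_\kappa}$. Then $U\mapsto\bigoplus_\kappa\Sym^\kappa\Fuk(U)$ is a factorizable family. It involves no branched covers.
\end{example}

From now on all sectors have dimension four. We put $k=\mathbb{F}_2$ and $R=k[\hbar]/\hbar^m$, where $m\ge1$ is arbitrary. Our constructions are made over $k[[\hbar]]$, so they are compatible as $m$ varies.

\begin{theorem}\label{thm:family}
For any system of blocks, counting branched covers defines a factorizable family of $R$-linear categories $\H(U)=\bigoplus_{\kappa\ge0}\H_\kappa(U)$. Suppose the blocks are Weinstein. Then:
\begin{enumerate}
\item $\H_\kappa(U)\otimes_Rk\simeq\Sym^\kappa\Fuk(U)$, naturally in $U$.
\item If $\Fuk(V)\to\Fuk(U)$ is an equivalence, then so is $\H(V)\to\H(U)$.
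\item Up to equivalence, $\H(U)$ depends only on the sector $U$.
\end{enumerate}
\end{theorem}

By a \emph{Weinstein gluing} we mean a Weinstein sector $X$ written as a union of Weinstein subsectors $X_L$ and $X_R$, whose overlap is $A=F\times T^*[0,1]$ for a Weinstein surface $F$, and is disjoint from $\partial X$.

\begin{theorem}\label{thm:gluing}
For a Weinstein gluing, $\H(A)$ is a monoidal category acting on $\H(X_L)$ and $\H(X_R)$, and the natural functor
$$\H(X_L)\otimes_{\H(A)}\H(X_R)\to\H(X)$$
is an equivalence.
\end{theorem}

The same argument handles cotangent bundles, where we can cut in both directions at once.

\begin{corollary}\label{cor:cotangent}
Let $M$ be a compact oriented surface. Fix a countable collection of closed disks in its interior, whose interiors form a basis for the topology there. Then
$$\H(T^*M)\simeq\colim_{D_1\sqcup\cdots\sqcup D_r\subset M}\ \H(T^*D_1)\otimes\cdots\otimes\H(T^*D_r).$$
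\end{corollary}

There is also a contravariant functoriality, which deforms the symmetric powers of Viterbo restriction.

\begin{theorem}\label{thm:restriction}
Let the Weinstein manifold $X'$ be obtained from the Weinstein manifold $X$ by attaching Weinstein handles. Then there is a localization functor $\H_\kappa(X')\to\H_\kappa(X)$. For a subcritical handle it is an equivalence. For a single critical handle its kernel is generated by tuples containing the cocore.
\end{theorem}

In particular, if $X'$ is built from $T^*L$ by attaching handles, then $\H(T^*L)$ is a localization of $\H(X')$. In Section \ref{sec:calc} we also show that, for every Weinstein four-manifold, $\H_\kappa(X)$ is a localization of a category glued from finitely many deformations of group algebras of Young subgroups of $S_\kappa$.

The proofs have three ingredients.
\begin{enumerate}
\item We set up the Floer theory so that a tuple can move in one block while standing still in the others. Disjoint union is then a strict operation, and all coherences hold on the nose.
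\item We show that a sufficiently small wrapping sees no branched curves, so continuation elements need no correction.
\item It follows that every comparison functor we need exists to all orders in $\hbar$. Whether it is an equivalence can then be decided at $\hbar=0$, where the question reduces to the descent theorem of \cite{GPS2}.
\end{enumerate}

\begin{remark}
The moduli spaces are those of \cite{Lip,CHT}, and wrapping by localization follows \cite{GPS1}. Representing identity morphisms by forgotten marked points is a known device; see \cite{Gan}. Reduction modulo the deformation parameter is standard for relative Fukaya categories \cite{Sei}. Corollary \ref{cor:cotangent} is a Floer-theoretic counterpart of the description of skein categories by factorization homology \cite{BBJ,Coo}.
\end{remark}

\begin{remark}
Our results fall short of the full prediction in three ways.
\begin{itemize}
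\item They are formal in $\hbar$. We prove no convergence, and so cannot specialize $\hbar$ to a nonzero number.
\item We work in characteristic two, to avoid orientations.
\item We treat only dimension four. In higher dimensions, constant components of positive genus require virtual methods. For the descent theorems, the dimension is used only in Proposition \ref{prop:curves}.
\end{itemize}
We also do not compare our wrapping with the Hamiltonian wrapping of \cite{HTY}.
\end{remark}

\noindent{\bf Notation.}
Lagrangians are connected, oriented, exact and cylindrical at infinity, and complexes are $\mathbb{Z}/2$-graded. The symbols $\Fuk$ and $\H$ denote derived categories of modules over the corresponding $A_\infty$ categories. Colimits and tensor products are taken among presentable linear categories. A \emph{tuple} is a nonempty finite set of pairwise disjoint Lagrangians, and its \emph{weight} is its cardinality.

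\section{Branched covers}

In this section we construct directed $A_\infty$ categories of tuples, before any wrapping.

\subsection{Recollections on sectors}

Near each boundary component of a Liouville sector there is a projection to the half plane $\mathbb{C}_{\mathrm{Re}\ge0}$ \cite[\S2]{GPS1}. We fix one for each hypersurface that occurs. A cylindrical compatible almost complex structure is \emph{adapted} to a sector if these projections are holomorphic near its boundary.

For such a structure, a connected holomorphic curve whose boundary and asymptotics lie inside the sector, away from a collar of its boundary, cannot enter that collar \cite[Lemma 2.41]{GPS1}. The proof is the open mapping theorem, so it holds for domains of any genus. We refer to this as \emph{confinement}.

\subsection{Curves}

Fix a system of blocks. For each block $B$, choose a sequence of tuples $\bL_B^1,\bL_B^2,\dots$ in the interior of $B$. We require all the Lagrangians chosen, in all blocks, to be pairwise transverse and without triple intersections. Further conditions are imposed in Section \ref{sec:wrap}.

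\begin{definition}
An \emph{object} $\bL$ is a region, called its support, together with one of the chosen tuples in each of its blocks. We write $\bL|_B$ for the part supported on blocks $\le B$.

We say $\bK\le\bL$ if the supports satisfy this relation and, for each block $B$ of $\bL$:
\begin{itemize}
\item $\bK|_B$ and $\bL|_B$ have the same total weight;
\item if $\bK|_B=\bL_B^i$ and $\bL|_B=\bL_B^j$, then $i\le j$.
\end{itemize}
\end{definition}

This is a partial order. Going down a chain, supports can only shrink, and within a fixed block indices can only decrease. So the terms of a chain containing a given Lagrangian are consecutive.

For transverse tuples of equal weight, $CF(\bL,\bK)$ is the free $k[[\hbar]]$-module on the following data: a bijection between the two tuples, and an intersection point for each matched pair. For objects $\bK\le\bL$, we put
$$\hom(\bL,\bK)=\bigotimes_{B}CF(\bL|_B,\bK|_B),$$
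where $B$ runs over the blocks of $\bL$ in which the two objects differ. In all other cases $\hom(\bL,\bK)=0$.

Consider a chain $\bL_0>\cdots>\bL_d$ of weight $\kappa$. Call it \emph{connected} if $\bL_0$ is supported on a single block $B$. Let $D$ be a disk with $d+1$ boundary marks, whose boundary arcs are labelled by the $\bL_i$. For a connected chain, a Floer datum is a family $J$ of almost complex structures adapted to $B$, parametrized by the points of the universal marked disk. For $d=1$ it is required to be translation invariant.

\begin{definition}
A \emph{curve} for a connected chain consists of a marked disk $D$, a holomorphic branched cover $\pi:S\to D$ of degree $\kappa$, and a continuous finite energy map $u:S\to B$, such that:
\begin{itemize}
\item $du\circ j=J_{\pi(\cdot)}\circ du$ away from the marks;
\item the $\kappa$ lifts of the $i$th boundary arc map to the $\kappa$ distinct members of $\bL_i$.
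\end{itemize}
We put $b=\kappa-\chi(S)$.
\end{definition}

A Lagrangian common to $\bL_{i-1}$ and $\bL_i$ is disjoint from the other members of both. So its sheet simply continues through the $i$th mark. The other sheets determine a generator of $\hom(\bL_{i-1},\bL_i)$. At the output mark, every sheet has a corner.

Now take an arbitrary chain. For each block $B$ of $\bL_0$, restrict the chain to $B$ and delete repetitions. The result is either a single object, which we ignore, or a connected chain. A curve for the original chain is a marked disk $D$ together with a curve for each of these connected chains. Each of these curves lies over $D$ with the irrelevant marks forgotten, and uses the Floer datum of its own chain. For $d=1$ we divide by simultaneous translation.

We choose the Floer data by induction on $d$. Over a boundary stratum of the moduli of disks, the datum must agree with those of the subchains, on the blocks where these are defined. Elsewhere we extend arbitrarily. This is possible because the spaces of adapted structures are contractible, and by confinement the extension does not affect the curves of the subchains. Forgetful maps do not preserve strip-like coordinates, so as usual we ask for agreement on ends and necks only up to exponentially decaying error.

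\begin{proposition}\label{prop:curves}
For generic Floer data, and for each chain, each choice of generators and each $b$, the moduli space of curves is regular. Its zero-dimensional part is finite. Its one-dimensional part is compactified by the two-level configurations appearing in the $A_\infty$ relations, and $b$ is additive on these.
\end{proposition}

\begin{proof}
The Fredholm theory and the gluing along strip-like ends are those of \cite{Lip,CHT}. We verify regularity and compactness for our class of data. We regard $(\pi,u)$ as a holomorphic curve in the six-manifold $D\times B$. In this dimension the index does not depend on $\chi(S)$.

\emph{Regularity.} Suppose $u$ is constant on a component of $S$. The members of a tuple are disjoint, so this component has degree one. There are no triple intersections, so it is a trivial strip, which is regular.

Every other component has a corner at the output. No other sheet converges to the same point there, so the component is somewhere injective. This happens away from $\partial B$, where $J$ may be varied freely. The usual argument \cite{Lip,McS} now shows that the universal moduli space is regular, and that its interior evaluation and $1$-jet maps are transverse to the conditions of having a double point or a critical point.

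For generic $J$, double points of $(\pi,u)$ therefore occur in codimension $6-4=2$, and critical points in codimension $6-2=4$. For a chain that is not connected, the moduli space is a fiber product over the moduli of disks. The data on its different blocks are independent, so it too is generically transverse. There are only countably many conditions in all.

\emph{Curves stay in a compact set.} By exactness, the generators determine the energy. Confinement keeps curves away from $\partial B$. Each component passes through an intersection point, the $J$'s are uniformly tame, and distinct Lagrangians separate at infinity. Monotonicity therefore bounds the diameter in terms of the energy, as in \cite[\S3.2]{GPS1}.

\emph{Limits.} For fixed $b$, Gromov compactness applies. A limit consists of levels, each lying over a disk or a strip. By exactness, there are no nonconstant components inside a fiber of $D\times B\to D$.

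Ghosts, meaning constant components, cannot attach at the boundary. Indeed, along the converging sequence, each component of the preimage of a small half disk is mapped by $u$ into a small ball. It therefore contains only one lift of the boundary, so it has degree one and is a half disk. In the same way, if a block stands still throughout some level, then its sheets over that level have zero energy and are unbranched. They disappear when the corresponding marks are forgotten, as in our definition.

Suppose that some level has an interior node. Delete the ghosts and normalize. The result is a curve of the same kind with the same index. There are two cases.
\begin{itemize}
\item A node joined two non-ghost branches, or a connected ghost was attached at two or more points. Then the new curve has a double point.
\item A ghost was attached at a single point. By stability it has positive genus. Since it arose as a limit of smooth curves, the attaching point is a critical point of $(\pi,u)$, by the theorem of Doan--Walpuski and Ekholm--Shende \cite{DW,ES}.
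\end{itemize}
Both cases have codimension at least two. So neither occurs in the closure of a moduli space of dimension at most one.

What remains is breaking into smooth levels. Additivity of the index gives the stated description.
\end{proof}

Define $\mu^d$ by counting rigid curves with weight $\hbar^b$. By the proposition, this gives a strictly unital directed $A_\infty$ category over $k[[\hbar]]$. Let $\O(U)=\bigsqcup_\kappa\O_\kappa(U)$ be the full subcategory of objects with support $\le U$. Its definition involves only curves in $U$.

\subsection{Disjoint unions}

\begin{lemma}\label{lem:strict}
Let $U_1\sqcup\cdots\sqcup U_r\le U$. Then union of objects extends to an $A_\infty$ multifunctor
$$\O(U_1)\times\cdots\times\O(U_r)\to\O(U),$$
whose only nonzero components are $f\mapsto1\otimes\cdots\otimes f\otimes\cdots\otimes1$. These multifunctors are strictly associative, symmetric and unital.
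\end{lemma}

\begin{proof}
For inputs from a single factor, the multifunctor equation holds because blocks that stand still are ignored.

Otherwise, suppose that $d_i$ inputs come from $\O(U_i)$, and that at least two of the $d_i$ are nonzero. Put $d=\sum d_i$. We must show that the sum of $\mu^d$ over all shuffles vanishes.

The part of a curve lying in $U_i$ sees only the output and its own $d_i$ marks. If $d_i\ge2$, these marks have $d_i-2$ moduli, and otherwise they have none. So the moduli space is a union of fibers of a forgetful map, and these fibers have dimension
$$d-2-\sum_i\max(d_i-2,0)=\sum_i\min(d_i,2)-2.$$
Hence there are no rigid curves unless $d=2$.

For $d=2$, a curve is a pair of parametrized strips, and it is rigid only if both are constant. So both shuffles of $f\otimes1$ and $1\otimes g$ give $f\otimes g$, and they cancel.

The last assertion is clear from the formula for the components.
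\end{proof}

\section{Wrapping}\label{sec:wrap}

\subsection{Recollections on wrapped categories}

Let $\O$ be a directed category, and $C$ a set of closed morphisms. The morphism complexes of the localization $\O[C^{-1}]$ are explicit bar complexes \cite[\S3.1]{GPS1}. In our case they are free over $k[[\hbar]]$, so localization commutes with derived base change to $R$ and to $k$. We use four further facts.

\begin{description}
\item[(W1)] \cite[\S3.1, \S3.5]{GPS1} Let $K=K^0<K^1<\cdots$ be a sequence that is cofinal in $\O$, with connecting morphisms that are composites of elements of $C$. Suppose that $\varinjlim H^*\O(K^j,-)$ inverts $C$. Then this direct limit is $H^*\O[C^{-1}](K,-)$.

\item[(W2)] \cite[Thm.~1.5 and its proof]{GPS2} Consider the category of product Lagrangians in $U^\kappa$, defined using split almost complex structures and split wrappings. Its module category is $\Fuk(U)^{\otimes\kappa}$, compatibly with inclusions of sectors.

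\item[(W3)] \cite[Thm.~1.14]{GPS2} For a Weinstein sector, $\Fuk$ is generated by finitely many pairwise disjoint Lagrangian disks, namely the cocores and the linking disks.

\item[(W4)] \cite[Thms.~1.20, 1.28, 1.35]{GPS2} Removing a mostly Legendrian stop takes the quotient by its linking disks. For a Weinstein gluing, $\Fuk(X)$ is the pushout of $\Fuk(X_L)\leftarrow\Fuk(A)\to\Fuk(X_R)$.
\end{description}

\subsection{Continuation elements}

The continuation element of a small positive isotopy $L\leadsto L^+$ is the unit of $HF(L^+,L)=H^*(L)$. For a tuple we want to take the tensor product of these units. We must check that branched curves do not contribute to its differential.

\begin{lemma}\label{lem:small}
Let $\bL^+$ be a sufficiently small positive pushoff of a tuple $\bL$ in a block $B$. Let $J$ be close to a fixed adapted structure. Then every curve for $\bL^+>\bL$ has $b=0$. In particular
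$$CF(\bL^+,\bL)=\bigotimes_iCF(L_i^+,L_i)\otimes_kk[[\hbar]]$$
as complexes. The required smallness is locally uniform in $\bL$.
\end{lemma}

\begin{proof}
Choose conical neighborhoods $N_i$ of the members $L_i$, at mutual distance at least $3\delta$, and take $L_i^+\subset N_i$. Then every generator matches $L_i^+$ with $L_i$. The energy of any curve tends to zero with the size of the pushoff.

If $b>0$, some component of $S$ has degree at least two, and so meets two different $N_i$. Being connected, it passes through a point at distance at least $\delta$ from all of them. Interior monotonicity gives a positive lower bound for its energy. This bound uses only uniform tameness of $J$, and is independent of the genus. For a small enough pushoff this is a contradiction.
\end{proof}

We now impose two conditions on the tuples $\bL_B^i$.
\begin{enumerate}
\item Every isotopy class of tuples in $B$ is represented.
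\item For each nonempty object $\bK$ with support $\le B$, there is a sequence $\bK=\bK^0<\bK^1<\cdots$, with $\bK^j$ supported on $B$ for $j\ge1$. Consecutive terms are related as in Lemma \ref{lem:small}, and the sequence wraps each member of $\bK$ cofinally in $B$.
\end{enumerate}
These conditions can be met. A single positive Hamiltonian flow on the interior of $B$ wraps every Lagrangian cofinally \cite[\S2]{GPS2}, and it preserves disjointness. Subdivide it finely and perturb generically. At each stage of the construction only countably many sequences are required, so we can produce all their terms in turn, by a diagonal enumeration.

Let $C(U)$ consist of the morphisms $c\otimes1$ of $\O(U)$, where $c$ is a continuation element from one of these sequences and $1$ refers to the remaining blocks.

\begin{definition}
$\H_\kappa(U)$ is the category of modules over $\O_\kappa(U)[C(U)^{-1}]\otimes_{k[[\hbar]]}R$.
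\end{definition}

The multifunctors of Lemma \ref{lem:strict} carry each $C(U_i)$ into $C(U)$. By the universal property of localization, they induce coherent functors $\bigotimes_i\H(U_i)\to\H(U)$.

\subsection{Reduction modulo $\hbar$}

\begin{proposition}\label{prop:mod}
In $\H_\kappa(U)\otimes_Rk$ we have
\begin{equation}\label{eq:hom}
H^*\hom(\bK,\bL)=\bigoplus_{\sigma\in S_\kappa}\ \bigotimes_{i=1}^\kappa HW_U(K_i,L_{\sigma(i)}).
\end{equation}
If $U$ is Weinstein, then $\H_\kappa(U)\otimes_Rk\simeq\Sym^\kappa\Fuk(U)$, naturally in $U$.
\end{proposition}

\begin{proof}
A curve with $b=0$ consists of $\kappa$ maps from the same disk. That is, it is a disk in $U^\kappa$, with product boundary conditions and a split almost complex structure. Let $\O^{\mathrm{ord}}(U)$ be the category over $k$ which counts these disks, and whose objects are our objects with an ordering of their members. The group $S_\kappa$ acts on it strictly, and freely on objects. The orbit category is $\O_\kappa(U)/\hbar$. From the bar complex one sees that the same is true after localization.

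Given $\bK$, wrap it in all blocks of $U$ simultaneously. The resulting sequence is cofinal among the objects having the same weight as $\bK$ in each block, and there are no morphisms to any other objects. In $\O^{\mathrm{ord}}(U)$, the direct limit in (W1) is $\bigotimes_iHW_U(K_i,L_i)$.

An element $c\otimes1$ acts on the moving factors by continuation maps. It acts on the stationary factors by the isomorphisms for change of almost complex structure. So it becomes invertible in the limit, and (W1) gives \eqref{eq:hom}.

Now consider the subcategory in which we keep, besides identities, only the morphisms $\bL\to\bK$ for which no block of $\bL$ stands still. This subcategory is natural in $U$. In it, all chains consist of mutually transverse product Lagrangians. The same application of (W1) shows that it has the same localization. So the localization of $\O^{\mathrm{ord}}(U)$ is the full subcategory of the category in (W2) on products of disjoint Lagrangians.

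Finally, let $U$ be Weinstein. A Lagrangian disk has arbitrarily many disjoint isotopic copies: take the graphs of small multiples of $dx_1$. So by (W3), products of disjoint Lagrangians generate $\Fuk(U)^{\otimes\kappa}$. Taking orbits gives the result.
\end{proof}

\section{Descent}

\subsection{Lifting equivalences}

\begin{lemma}\label{lem:nak}
Let $\Phi:\mathcal{C}\to\mathcal{C}'$ be an $R$-linear functor between compactly generated categories, which preserves colimits and compact objects. If $\Phi\otimes_Rk$ is an equivalence, then so is $\Phi$.
\end{lemma}

\begin{proof}
As an $R$-module, $R$ is a finite iterated extension of copies of $k$. So an object of any $R$-linear category vanishes as soon as its derived reduction to $k$ vanishes.

Morphism complexes out of compact objects commute with reduction. Apply the previous observation to the cone of $\hom(c,c')\to\hom(\Phi c,\Phi c')$, with $c$ and $c'$ compact. This shows that $\Phi$ is fully faithful.

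If an object is right orthogonal to the image of $\Phi$, then its reduction is right orthogonal to the image of $\Phi\otimes_Rk$. So the reduction is zero, and hence so is the object.
\end{proof}

\begin{proposition}\label{prop:transfer}
Let the blocks be Weinstein, and let $\D$ be a set of regions $\le U$. Suppose that
$$\colim_{V\in\D}\ \Fuk(V)^{\otimes\kappa}\to\Fuk(U)^{\otimes\kappa}$$
is an equivalence. Then so is $\colim_{V\in\D}\H_\kappa(V)\to\H_\kappa(U)$.
\end{proposition}

\begin{proof}
All functors in the diagram come from functors of small categories, so Lemma \ref{lem:nak} applies. Reduction to $k$ commutes with colimits, and so do homotopy orbits. By Proposition \ref{prop:mod}, the reduction of our functor is therefore obtained from the displayed one by taking homotopy orbits of $S_\kappa$.
\end{proof}

We also need a version for quotients. Let $G$ be a finite set of disjoint disks generating $\Fuk(U)$, and let $E\subset G$. Consider tuples made of parallel copies of members of $G$. We write $\H_\kappa(U)/E$ for the quotient by those tuples in which some member of $E$ occurs.

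\begin{proposition}\label{prop:quot}
Let $V\le U$ be Weinstein, with sets $E_V$ and $E_U$ as above. Suppose that the inclusion induces an equivalence $\Fuk(V)/E_V\to\Fuk(U)/E_U$. Then it induces an equivalence $\H_\kappa(V)/E_V\to\H_\kappa(U)/E_U$.
\end{proposition}

\begin{proof}
The tensor product preserves colimits in each variable. So $(\Fuk(U)/E)^{\otimes\kappa}$ is the quotient of $\Fuk(U)^{\otimes\kappa}$ by the products of generators having some factor in $E$. By Proposition \ref{prop:mod}, the reduction of $\H_\kappa(U)/E$ is thus $\Sym^\kappa(\Fuk(U)/E)$.

A tuple containing a member of $E_V$ therefore has zero reduction in $\H_\kappa(U)/E_U$, and so is zero there. Hence the functor descends to the quotients. Now apply Lemma \ref{lem:nak}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:family} and \ref{thm:gluing}}

\begin{proof}[Proof of Theorem \ref{thm:family}]
The structure functors were constructed in Section \ref{sec:wrap}. The functor $\H(U)\otimes\H(V)\to\H(U\sqcup V)$ hits every generating object. By \eqref{eq:hom}, it is fully faithful modulo $\hbar$. So it is an equivalence by Lemma \ref{lem:nak}, and the family is factorizable.

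Assertion (1) is Proposition \ref{prop:mod}. Assertion (2) is Proposition \ref{prop:transfer} with $\D=\{V\}$.

For (3), recall that only curves in $U$ enter the definition of $\H(U)$. It suffices to compare two choices of blocks, tuples and Floer data, of which one is generic with respect to the other. Form a system containing both. Add a new copy of each component of $U$, placed above all the blocks it contains, and extend the choices to this system. By (2), each of the two original categories maps by an equivalence to the category of the new copy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gluing}]
Let $t:X\to[0,1]$ be the projection on $A$, extended by constants. As blocks we take the components of $X$ and of the sectors
$$\{t\le a\},\qquad\{a\le t\le a'\},\qquad\{t\ge a'\},$$
for rational $0<a<a'<1$. An inclusion between two sectors of the same type is deformation equivalent to the identity. It therefore induces an equivalence on $\Fuk$ \cite{GPS1}, and hence on $\H$.

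Let $\D$ be the poset of regions obtained from $X$ by deleting a positive finite number of separated open gaps $\{a<t<a'\}$. Sending a region to its ordered set of gaps gives a functor $\D\to\Delta^{op}$. This functor is the localization at the isotopy equivalences.

A factorizable family that inverts the isotopy equivalences determines an algebra, a right module and a left module. The induced simplicial object is their bar construction \cite[Prop.~2.19, Lemma 3.11]{AF}. (Only finite configurations of endpoints occur in these statements, so we may restrict to rational ones.) Thus $\H(A)$ is monoidal, and
$$\H(X_L)\otimes_{\H(A)}\H(X_R)=\colim_{V\in\D}\H(V).$$

Apply the same description to $\Fuk$, with direct sum as the monoidal structure. For this structure the bar construction computes the pushout. So $\colim_\D\Fuk(V)=\Fuk(X)$, by (W4).

Since $\Delta^{op}$ is sifted, geometric realizations commute with tensor powers. Hence, for every $\kappa$,
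$$\colim_{V\in\D}\ \Fuk(V)^{\otimes\kappa}=\Big(\colim_{V\in\D}\Fuk(V)\Big)^{\otimes\kappa}=\Fuk(X)^{\otimes\kappa}.$$
Proposition \ref{prop:transfer} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cotangent}]
As blocks we take the components of $T^*M$ and the cotangent bundles of the given disks, ordered by containment in the interior. For a subsurface $V$ there is a natural equivalence $\Fuk(T^*V)\simeq\Loc(V)$ \cite{GPS3}. So $\Fuk(T^*V)^{\otimes\kappa}\simeq\Loc(V^\kappa)$.

Given $\kappa$ interior points of $M$, the disjoint unions of disks whose interiors contain them form a cofiltered poset. By the Seifert--van Kampen theorem \cite[Thm.~A.3.1]{Lur}, $M^\kappa$ is the homotopy colimit of the spaces $V^\kappa$. Since $\Loc$ preserves colimits, Proposition \ref{prop:transfer} applies. Factorization identifies the terms of the colimit.
\end{proof}

\section{Calculations}\label{sec:calc}

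\subsection{Thimbles}

\begin{example}
The category $\Fuk(T^*D^2)$ is generated by a cotangent fiber, whose endomorphism algebra is $k$. Here Floer complexes are $\mathbb{Z}$-graded, with $\hbar$ in degree zero. By Proposition \ref{prop:mod}, $\H_\kappa(T^*D^2)$ is generated by a tuple of $\kappa$ fibers. Its endomorphism algebra $\mathsf{H}_\kappa$ is concentrated in degree zero, is free of rank $\kappa!$ over $R$, and reduces to $k[S_\kappa]$.
\end{example}

\begin{proposition}
Let $X$ be a Weinstein four-manifold, presented by a Lefschetz fibration with $r$ critical points. Let $X^-\subset X$ be the corresponding sector. Then $\H_\kappa(X^-)$ has a semiorthogonal decomposition whose pieces are the categories of modules over
$$\mathsf{H}_{\kappa_1}\otimes\cdots\otimes\mathsf{H}_{\kappa_r},\qquad\kappa_1+\cdots+\kappa_r=\kappa.$$
Moreover $\H_\kappa(X)=\H_\kappa(X^-)/E$, where $E$ is the set of linking disks of the core of the fiber.
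\end{proposition}

Every Weinstein four-manifold has such a presentation, up to deformation \cite{GP}.

\begin{proof}
The thimbles are disjoint, and they form a full exceptional collection in $\Fuk(X^-)$ \cite{GPS2}. So the tuples with $\kappa_i$ copies of the $i$th thimble generate $\H_\kappa(X^-)$.

By \eqref{eq:hom}, modulo $\hbar$ the morphisms between such tuples go in only one direction, for the dominance order on $(\kappa_1,\dots,\kappa_r)$. A complex with acyclic reduction is acyclic, so the same holds over $R$.

The thimbles are the cotangent fibers of $r$ disjoint subsectors $T^*D^2$. This gives a map from $\bigotimes_i\mathsf{H}_{\kappa_i}$ to the endomorphisms of the corresponding tuple. By \eqref{eq:hom} it is a quasi-isomorphism modulo $\hbar$, and hence over $R$.

The last assertion follows from (W4) and Proposition \ref{prop:quot}.
\end{proof}

\subsection{Handles}

\begin{proof}[Proof of Theorem \ref{thm:restriction}]
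It suffices to treat one handle. Let $X^-$ be the sector obtained by stopping $X$ at the attaching sphere. Up to deformation, it embeds both in $X$ and in $X'$.

Suppose the handle is critical. Let $\Delta$ be the linking disk of the attaching circle. In $X'$ it becomes the cocore. By stop removal, $\Fuk(X)=\Fuk(X^-)/\Delta$. By (W4), $\Fuk(X')$ is the pushout of
$$\Fuk(X^-)\leftarrow\Fuk(T^*S^1\times T^*[0,1])\to\Fuk(T^*D^2).$$
The last two categories are generated by $\Delta$, so $\Fuk(X^-)/\Delta\to\Fuk(X')/\Delta$ is an equivalence. Applying Proposition \ref{prop:quot} twice, we obtain
$$\H_\kappa(X')\longrightarrow\H_\kappa(X')/\Delta\ \xleftarrow{\ \sim\ }\ \H_\kappa(X^-)/\Delta\ \xrightarrow{\ \sim\ }\ \H_\kappa(X).$$
This is the required localization.

If the handle is subcritical, there is no linking disk, and the categories of the handle and of the overlap both vanish. The same diagram, with no quotients taken, then consists of equivalences.
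\end{proof}

\end{document}
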